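\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{prop}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\newtheorem{observation}[Th]{Observation}
\theoremstyle{definition}
\newtheorem{DEF}[Th]{Definition}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\sib}[1]{\Sigma^{\mathrm b}_{#1}}
\newcommand{\pib}[1]{\Pi^{\mathrm b}_{#1}}
\newcommand{\sip}[1]{\Sigma^{\mathrm p}_{#1}}
\newcommand{\Pt}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\PLS}{\mathrm{PLS}}
\newcommand{\Univ}{\mathrm{Th}_\forall}
\newcommand{\Stu}{\mathcal{S}}
\newcommand{\best}{\mathrm{best}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\krajicek}{Kraj{\'\i\v{c}}ek}

\begin{document}

\title{On the gap between length induction and induction\\
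in Bounded Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We investigate what it takes to separate Buss' theories $\rS^i_2$ and
$\rT^i_2$. The neighbouring inclusion $\rT^i_2\subseteq\rS^{i+1}_2$ has been
known since 1991 to be strict unless the polynomial time hierarchy collapses.
We show that no relativising proof gives the same for
$\rS^1_2\subseteq\rT^1_2$. There is an oracle relative to which the polynomial
time hierarchy is infinite, even with exponential lower bounds, while
$\rS^1_2$ and $\rT^1_2$ coincide over the true universal sentences. Relative to
this oracle we also have $\Pt^{\NP}=\Pt^{\NP}[O(\log n)]$.

Hardness on average, in contrast, separates the theories at every level. If
$\rS^i_2=\rT^i_2$, then all $\sip i$ search problems are easy on average for
polynomial size circuits with a $\sip{i-1}$-oracle. In particular, the
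existence of one-way functions implies $\rS^1_2\neq\rT^1_2$.
\end{abstract}

\section{Introduction and Related Work}

Buss \cite{Buss86} stratified Bounded Arithmetic into a chain of theories
\[
  \rS^1_2\subseteq\rT^1_2\subseteq\rS^2_2\subseteq\rT^2_2\subseteq\dots\enspace,
\]
where $\rT^i_2$ has induction for $\sib i$-formulae, and $\rS^i_2$ has this
induction only up to the lengths of numbers. Whether the inclusions are strict
is a central problem of the subject. The usual attack is to determine the search
problems definable in each theory, and then to compare them. Aehlig and
Beckmann \cite{AB} showed that the classical solutions to the first task all
come from one algorithm, which follows a path through a derivation after
cut-reduction. This paper is about the second task. The main known results are
the following.
\begin{itemize}
\item
\krajicek, Pudl\'ak and Takeuti \cite{KPT} proved that $\rT^i_2=\rS^{i+1}_2$
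makes the polynomial time hierarchy collapse. Buss \cite{Buss95} and Zambella
\cite{Zambella} added that the hierarchy of theories then collapses as well.
\item
\krajicek\ \cite{Kra93} proved that $\rS^i_2=\rT^i_2$ implies
$\Pt^{\sip i}=\Pt^{\sip i}[O(\log n)]$, that is, logarithmically many oracle
queries are as good as polynomially many.
\item
Buss and \krajicek\ \cite{BK} characterised the $\sib1$-definable search
problems of $\rT^1_2$ by polynomial local search. Thus $\rS^1_2=\rT^1_2$ implies
$\PLS=\FP$, which contradicts, for example, suitable assumptions on
obfuscation \cite{HY}.
\end{itemize}
So every second inclusion is strict if the polynomial time hierarchy is
infinite. To our knowledge it has remained open whether this assumption also
separates $\rS^i_2$ from $\rT^i_2$, and whether $\rS^i_2=\rT^i_2$ would propagate
to the higher theories.

\bigskip

Our main result answers both questions negatively for $i=1$, as far as
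relativising proofs are concerned. Some care is needed to say what this means.
The theories $\rS^1_2(\alpha)$ and $\rT^1_2(\alpha)$ with an uninterpreted
predicate $\alpha$ are known to differ, so nothing is gained by assuming that
they agree. To speak about one particular oracle $A$, we add to both theories the
set $\Univ(A)$ of universal sentences which are true when $\alpha$ is interpreted
by $A$. Witnessing arguments are insensitive to such axioms, and the three
implications to complexity classes listed above hold in this setting for
every~$A$. We prove the following in Theorem~\ref{th:oracle} and
Corollary~\ref{cor:oracle}.
\begin{quote}
There is an oracle $A$ such that $\rS^1_2(\alpha)+\Univ(A)$ proves
$\rT^1_2(\alpha)$, and the polynomial time hierarchy relative to $A$ is infinite.
Over $\Univ(A)$, all inclusions $\rT^i_2(\alpha)\subseteq\rS^{i+1}_2(\alpha)$ are
strict.
\end{quote}
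The lower bounds for the levels of the hierarchy are of the form
$2^{\varepsilon n}$. Hence even this much worst-case hardness does not help.
Relative to $A$ we also obtain $\Pt^\NP=\Pt^\NP[O(\log n)]$. We are not aware
of an earlier oracle for which this equality holds without a collapse of the
hierarchy.

Our second result shows which kind of hardness does help, see
Corollaries~\ref{cor:average} and~\ref{cor:owf}.
\begin{quote}
Let $i\ge1$. If some $\sip i$ search problem is hard on average for polynomial
size circuits with a $\sip{i-1}$-oracle, then $\rS^i_2\neq\rT^i_2$. If one-way
functions exist, then $\rS^1_2\neq\rT^1_2$.
\end{quote}
Here it suffices that every such circuit family fails on a fixed inverse
polynomial fraction of the inputs, for infinitely many lengths.

\bigskip

Both results are obtained from the model of optimisation with counterexamples
due to \krajicek, Pudl\'ak and Sgall \cite{KPS}. A polynomial time student
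proposes solutions to a maximisation problem, and a teacher replies with better
ones for as long as these exist. Over the true universal sentences,
$\rS^1_2=\rT^1_2$ says exactly that students can always finish after
polynomially many replies.

To derive average-case algorithms from a student, we describe more random
instances than the student has rounds by one short seed, and let the teacher
solve them in order. At some point the student has to solve an instance on its
own. For the oracle, we give the student free access to all solutions which can
be verified from a random sample containing most bits of the oracle. The main
combinatorial point (Lemma~\ref{lem:sampling}) is that the teacher can then
improve on the student only a few times, although the teacher knows the sample
and has exponentially many replies to choose from. The bits outside the sample
still suffice to hide an arbitrary input to a Sipser function.

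\bigskip

Several ideas are taken from earlier work. Students with polynomially many
rounds were extracted from $\rS^i_2$-proofs by \krajicek\ \cite{Kra92} and
Pudl\'ak \cite{Pud92}; we include a proof. Nisan--Wigderson designs \cite{NW} were
used against students with constantly many rounds by \krajicek\ \cite{Kra11},
and later by Pich and Santhanam \cite{PS}. In our setting the order on solutions
removes the need to guess the course of the dialogue. Cook and Thapen \cite{CT}
used a cryptographic assumption to show that replacement is unprovable in
$\mathrm{PV}$, and Je\v{z}il and Tsintsilidas \cite{JT} obtained further
conditional separations from students with restricted adaptivity.

Oracles which disclose more and more of a random object to longer and longer
queries were used by Impagliazzo \cite{Imp} and by Hirahara and Nanashima
\cite{HN} to separate average-case from worst-case complexity. Buhrman et al.\
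\cite{BFKRV} constructed an oracle with an infinite polynomial time hierarchy
relative to which all total $\NP$ search problems are easy. That result does not
cover maximisation, where optimality cannot be checked in polynomial time.

Two questions are left open. We construct the oracle only for $i=1$, and we do
not exclude a non-relativising proof that $\rS^1_2=\rT^1_2$ makes the polynomial
time hierarchy collapse.

\section{Bounded Arithmetic}

We identify numbers with binary strings in the usual way, and write $|x|$ for
the length of $x$.

\begin{DEF}[Theories]
The language $\mathcal L(\alpha)$ has the relation symbols $=$ and $\le$, and a
function symbol for every clocked polynomial time machine with oracle~$\alpha$.
A $\sib i(\alpha)$-formula consists of at most $i$ alternating bounded
quantifiers, starting with an existential one, in front of a quantifier free
formula. The class $\pib i(\alpha)$ is defined dually.

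For $i\ge1$, the theory $\rS^i_2(\alpha)$ consists of the usual universal axioms
for the function symbols together with
\[
 \varphi(0)\land(\forall x)(\varphi(x)\to\varphi(x+1))\to(\forall x)\varphi(|x|)
\]
for $\varphi\in\sib i(\alpha)$. The theory $\rT^i_2(\alpha)$ has the conclusion
$(\forall x)\varphi(x)$ instead. Dropping the oracle gives $\rS^i_2$ and
$\rT^i_2$.
\end{DEF}

The last two theories are extensions by definitions of Buss' original ones.

\begin{DEF}
For an oracle $B$, let $\Univ(B)$ be the set of universal
$\mathcal L(\alpha)$-sentences which hold in $\NN$ when $\alpha$ is interpreted
by $B$.
\end{DEF}

We use two standard facts, see \cite{Buss86,Kra95}.

\begin{prop}[Buss]\label{prop:buss}
\mbox{}
\begin{enumerate}
\item
For $\varphi\in\sib i$, the theory $\rT^i_2$ proves: if $\varphi(0)$, then for
every $a$ there is a greatest $y\le a$ with $\varphi(y)$. The same holds with
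$\alpha$.
\item
Let $\beta$ be a second oracle symbol, and let $\theta$ be quantifier free. If
$\rS^1_2(\alpha,\beta)$ proves $(\forall x)(\exists y)\theta(x,y)$, then some
polynomial time oracle machine computes such a $y$ from $x$, for all
interpretations of $\alpha$ and $\beta$.
\end{enumerate}
\end{prop}

The second part remains true if we add $\Univ(B)$ to the theory and interpret
$\alpha$ by $B$. Indeed, the axioms of $\Univ(B)$ used in a proof can be combined
into one axiom $(\forall y)\pi(y)$, and we apply the proposition to
$\theta(x,y)\lor\neg\pi(y)$.

\section{Students and teachers}

\begin{DEF}
A \emph{maximisation problem relative to $B$} is a predicate $F(x,y)$ in
$\Pt^B$, together with a term $t$, such that $F(x,0)$ always holds and $F(x,y)$
implies $y\le t(x)$. We call $y$ \emph{feasible} for $x$ if $F(x,y)$. The
greatest feasible number is the \emph{optimum}. By $\mathrm{Max}(F)$ we denote the
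sentence
\[
 (\forall x)(\exists y)\big(F(x,y)\land(\forall z)(F(x,z)\to z\le y)\big)\enspace.
\]
\end{DEF}

\begin{DEF}
A \emph{student} for $F$ is a function $\Stu\in\FP^B$ which maps $x$ and a finite
list of numbers to a number feasible for $x$, its \emph{proposal}. A
\emph{dialogue} for $x$ is a list $y_1,\dots,y_r$ of feasible numbers with
\[
  y_j>\Stu(x,(y_1,\dots,y_{j-1}))\qquad\text{for } 1\le j\le r\enspace.
\]
The student is \emph{successful} if the lengths of all dialogues for $x$ are
bounded by a polynomial in $|x|$. We say that \emph{$B$ has students} if every
maximisation problem relative to $B$ has a successful student.
\end{DEF}

A dialogue cannot be extended if and only if the proposal made after it is the
optimum.

\begin{prop}[cf.\ \cite{Kra92,Pud92}]\label{prop:witnessing}
A maximisation problem $F$ relative to $B$ has a successful student if and only
if $\rS^1_2(\alpha)+\Univ(B)$ proves $\mathrm{Max}(F)$.
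\end{prop}

\begin{proof}
Assume that $\mathrm{Max}(F)$ is provable. Let $h(x,y)\le t(x)$ be a number whose
bits are read off a new oracle $\beta$. Then
$\rS^1_2(\alpha,\beta)+\Univ(B)$ proves
\[
 (\forall x)(\exists y)\big(F(x,y)\land(F(x,h(x,y))\to h(x,y)\le y)\big)\enspace.
\]
By Proposition~\ref{prop:buss} a polynomial time machine $M$ with access to $B$
and $h$ finds such a $y$, for every $h$. We may assume that $M$ finally queries
$h$ on its own output. For the fixed input $x$, we take $h$ to vanish when its
first argument differs from $x$, and we omit that argument.

Let $\tau$ be a list of feasible numbers. If $y$ is feasible and some entry of
$\tau$ exceeds $y$, let $h_\tau(y)$ be the first such entry. Otherwise let
$h_\tau(y)=0$. Call $y$ \emph{open} if it is feasible and no entry exceeds it. All
values of $h_\tau$ are feasible, so the output of $M$ with $h=h_\tau$ is open. The
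student proposes the first open query in this run. (On lists with infeasible
entries it proposes $0$.)

Now append a feasible number greater than the proposal to $\tau$. The answers to
all earlier queries stay the same, and the old proposal is no longer open. Hence
the first open query occurs strictly later in the new run. The running time of
$M$ therefore bounds the length of dialogues.

Conversely, let $\Stu$ be successful. Choose a term $b$ such that every dialogue
for $x$ has a code below $b(x)$ and a length below $|b(x)|$. Being a dialogue is
a predicate in $\Pt^B$. Thus ``there is a dialogue for $x$ of length $r$ with
code below $b(x)$'' is a $\sib1(\alpha)$-formula $\psi(r)$. From $\Univ(B)$ we get
$\psi(0)$ and $\neg\psi(|b(x)|)$. Length induction yields an $r$ with $\psi(r)$ and
$\neg\psi(r+1)$. Take a dialogue of length $r$, and the proposal $y$ made after it.
That $y$ is feasible, and that any feasible $z>y$ extends the dialogue to one of
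length $r+1$ with code below $b(x)$, are instances of sentences in $\Univ(B)$.
Hence $y$ is the optimum.
\end{proof}

\begin{cor}\label{cor:level1}
$\rS^1_2(\alpha)+\Univ(B)$ proves $\rT^1_2(\alpha)$ if and only if $B$ has
students.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:buss}, $\rT^1_2(\alpha)+\Univ(B)$ proves every
$\mathrm{Max}(F)$. For the converse, consider induction up to $a$ on
$\varphi(u)=(\exists w\le s)\theta(u,w)$. We may assume that $s$ depends only on
$a$ and the parameters. Declare feasible the number $0$, and all
$1+u(s+1)+w$ with $u\le a$, $w\le s$ and $\theta(u,w)$. If $\varphi(0)$ holds, the
optimum gives the greatest $u\le a$ with $\varphi(u)$. The induction step then
implies $u=a$.
\end{proof}

\begin{cor}\label{cor:leveli}
Let $i\ge1$, and let $B$ be $\sip{i-1}$-complete, with $B=\emptyset$ for $i=1$. If
$\rS^i_2$ together with all true $\forall\pib i$-sentences proves $\rT^i_2$, then
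$B$ has students.
\end{cor}

\begin{proof}
All quantifiers of a $\pib{i-1}$- or $\sib{i-1}$-formula have Skolem functions in
$\FP^B$. So over $\Univ(B)$ such a formula is equivalent to a quantifier free one,
and every $\sib i$-formula is equivalent to a $\sib1(\alpha)$-formula. It follows
that $\rS^1_2(\alpha)+\Univ(B)$ contains $\rS^i_2$ and all true
$\forall\pib i$-sentences. By assumption it contains $\rT^i_2$.

A predicate $F\in\Pt^B$ is defined by a $\sib i$-formula whose outermost witness
is the computation of $F$, together with certificates for the positive oracle
answers. This witness is computable in $\FP^B$, so the equivalence of $F$ with the
formula follows from $\Univ(B)$. By Proposition~\ref{prop:buss} the theory proves
$\mathrm{Max}(F)$, and Proposition~\ref{prop:witnessing} applies.
\end{proof}

\begin{observation}\label{obs:classes}
If $B$ has students, then $\Pt^\NP=\Pt^\NP[O(\log n)]$ and $\PLS=\FP$ hold
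relative to $B$.
\end{observation}

\begin{proof}
For a successful student, the maximal length of a dialogue for $x$ is found by
binary search with $O(\log|x|)$ queries to $\NP^B$. Any dialogue of this length
leads to the optimum. So one more query determines any given bit of the optimum.
Every language in $\Pt^{\NP^B}$ reduces to computing such a bit \cite{Krentel}:
let a feasible number list guessed oracle answers in its leading bits, followed
by the resulting output and by certificates for the positive answers.

For a local search problem, code each solution as a positive number with its
value in the leading bits. The teacher can then be played in polynomial time. It
answers the proposal $0$ by the initial solution, and any other proposal by its
neighbour, until a local optimum is proposed.
\end{proof}

\section{Students and average-case complexity}

\begin{DEF}
An \emph{$\NP^B$ search problem} is a relation $R(x,w)$ in $\Pt^B$ in which $|w|$
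is polynomially bounded in $|x|$. It is \emph{easy on average} if for every $c$
there are polynomial size circuits $C_n$ with $B$-gates such that, for all large
$n$,
\[
 \Pr_{x\in\{0,1\}^n}\big[(\exists w)R(x,w)\text{ and }\neg R(x,C_n(x))\big]
 \le n^{-c}\enspace.
\]
For $B$ as in Corollary~\ref{cor:leveli} we speak of \emph{$\sip i$ search
problems}.
\end{DEF}

We first obtain circuits which succeed on a small fraction of the inputs.

\begin{lem}\label{lem:weak}
Assume that $B$ has students. Let $Q(u,z,w)$ be in $\Pt^B$, with $|w|$
polynomially bounded in $|u|+|z|$. There is a polynomial $r$ such that the
following holds for all large $\ell$ and all $u$ with $|u|\le\ell$. If all but a
fraction $1/r(\ell)$ of the $z\in\{0,1\}^\ell$ have a witness $w$ with $Q(u,z,w)$,
then some circuit of size $r(\ell)$ with $B$-gates finds a witness for at least a
fraction $1/r(\ell)$ of them.
\end{lem}

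\begin{proof}
Let $q\le2\ell$ be the least prime with $q\ge\ell$. For $j\in\NN$, let
$g_j\in\mathbb F_q[X]$ be the polynomial whose coefficients are the digits of $j$
in base $q$. A \emph{seed} is a $0$-$1$ matrix $s$ with $\ell$ rows and $q$ columns.
We put
\[
  z_j(s):=\big(s_{a,g_j(a)}\big)_{a<\ell}\in\{0,1\}^\ell\enspace.
\]
Consider the following maximisation problem. An input is a tuple
$x=(1^\ell,u,s,M)$ with $M<2^\ell$. The feasible numbers are $0$ and the codes of
the pairs $(j,w)$ with $1\le j\le M$ and $Q(u,z_j(s),w)$. The \emph{index} $j$ is
written in the leading bits, so that a greater index gives a greater code. Let
$\Stu$ be a successful student.

The inputs have length $O(\ell^2)$, whatever $M$ is. So there is a constant $d$
such that, for large $\ell$, all dialogues are shorter than $\ell^d$. Only now we
choose $M:=\ell^d$. The polynomials $g_1,\dots,g_M$ are distinct and have degree
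at most $d$. Hence any two of the strings $z_1(s),\dots,z_M(s)$ have at most $d$
entries of $s$ in common.

Assume that the fraction of $z$ without a witness is at most $1/(2M)$. Then for
at least half of the seeds all $z_j(s)$ with $1\le j\le M$ have witnesses. For
such a seed, let $y_j(s)$ code the pair of $j$ and the least witness for $z_j(s)$.
The list $y_1(s),\dots,y_M(s)$ is too long to be a dialogue. Thus there is a $j$
with
\[
  \Stu\big(x,(y_1(s),\dots,y_{j-1}(s))\big)\ge y_j(s)\enspace.
\]
This proposal is feasible and has an index $j'$ with $j\le j'\le M$, so it
contains a witness for $z_{j'}(s)$.

Fix a pair $(j,j')$ which occurs in this way for at least a fraction $1/(2M^2)$ of
all seeds. By averaging, we can also fix all entries of $s$ outside $z_{j'}(s)$
without decreasing this fraction. Then $s$ is a function of $z:=z_{j'}(s)$. For
$a<j$ we have $a\neq j'$, so $y_a(s)$ depends on at most $d$ bits of $z$. It can be
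stored in a table with $2^d$ rows, filled arbitrarily where no witness exists.
The required circuit computes $s$ from $z$, looks up $y_1(s),\dots,y_{j-1}(s)$, and
outputs the witness in the proposal of $\Stu$.
\end{proof}

The success probability is amplified by a direct product argument in the style
of Yao \cite{Yao82}.

\begin{Th}\label{th:average}
If $B$ has students, then every $\NP^B$ search problem is easy on average.
\end{Th}

\begin{proof}
Fix $R$ and $c\ge1$, and let $n$ be large. Put $\varepsilon:=n^{-c}/3$ and
$k:=n/\varepsilon^2$. Let $W\subseteq\{0,1\}^n$ be the set of instances which have
a witness, and let $\vartheta$ be its density. Let $t$ be the least non-negative
integer with $t\ge(\vartheta-\varepsilon)k$.

We apply Lemma~\ref{lem:weak} with $u=(n,t)$ and $\ell=nk$. The relation
$Q(u,z,w)$ says that $z=(x_1,\dots,x_k)$ and $w=(w_1,\dots,w_k)$, and that
$R(x_a,w_a)$ holds for at least $t$ indices $a$. By Hoeffding's inequality, the
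fraction of $z$ without a witness is at most $e^{-2\varepsilon^2k}=e^{-2n}$. We
obtain a polynomial size circuit $D$ which finds a witness with probability at
least $\gamma:=1/r(nk)$.

A \emph{trial} on $x$ picks $a$ at random, sets $x_a:=x$, picks the other
coordinates at random, and returns the $a$-th output of $D$. Let $\sigma(x)$ be the
probability that it returns a witness for $x$, and let
\[
   H:=\{x\in W\colon\sigma(x)<\gamma/(2k)\}\enspace.
\]
For random $z$, the expected number of coordinates which lie in $H$ and are solved
by $D$ is $k\cdot\mathbb E_x[1_H(x)\sigma(x)]\le\gamma/2$.

Suppose that $H$ has density at least $3\varepsilon$. By Hoeffding's inequality,
except with probability $e^{-2n}$, at most $(\vartheta-2\varepsilon)k<t$ coordinates
lie in $W\setminus H$. Hence $D$ solves a coordinate in $H$ with probability at
least $\gamma-e^{-2n}>\gamma/2$, a contradiction. So $H$ has density below $n^{-c}$.

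On any $x\in W\setminus H$, the probability that $2kn/\gamma$ independent trials
all fail is at most $e^{-n}<2^{-n}$. Some choice of the random bits therefore
works for all such $x$. The circuit $C_n$ performs these trials and checks their
results with $R$.
\end{proof}

Together with Corollary~\ref{cor:leveli} we obtain the separation.

\begin{cor}\label{cor:average}
Let $i\ge1$. If some $\sip i$ search problem is not easy on average, then
$\rS^i_2\neq\rT^i_2$. Moreover, $\rS^i_2$ does not prove $\rT^i_2$ even with the help
of all true $\forall\pib i$-sentences.
\end{cor}

Impagliazzo and Levin \cite{IL} proved that if all $\NP$ search problems are easy
on average under the uniform distribution, then the same holds under every
polynomial time samplable distribution; see \cite[Chapter~5]{BT}. Their
reduction is randomised, so it applies to circuits. Inverting a polynomial time
function on the image of a random input is a search problem of the latter kind.

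\begin{cor}\label{cor:owf}
If there is a one-way function secure against polynomial size circuits, then
$\rS^1_2\neq\rT^1_2$.
\end{cor}

\section{A sampling lemma}

We now prepare the oracle construction. The following definition isolates what
we need to know about a maximisation problem. The reader may think of $Y$ as the
feasible numbers, of $Q_y$ as the oracle bits needed to verify $y$, and of $U$ as
the bits which are withheld from the student.

\begin{DEF}
Let $P$ be a finite set of \emph{positions}, and let $Y$ be a finite linearly
ordered set. Let sets $Q_y\subseteq P$ be given for $y\in Y$, with
$Q_{\min Y}=\emptyset$. For $U,X\subseteq P$ we put
\[
  \best_U(X):=\max\{y\in Y\colon Q_y\cap U\subseteq X\}\enspace.
\]
A \emph{$U$-chain} is a list $y_1,\dots,y_r$ of elements of $Y$ with
\[
  y_j>\best_U(Q_{y_1}\cup\dots\cup Q_{y_{j-1}})
  \qquad\text{for }1\le j\le r\enspace.
\]
\end{DEF}

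A union bound over all possible chains is too expensive, since $Y$ will be of
exponential size. Instead, we describe the effect of a chain by only
$\log(r+1)$ bits per element.

\begin{lem}\label{lem:sampling}
Assume that every $Q_y$ has at most $m$ elements, where $m\ge1$. Let $U$ contain
each position independently with probability $p$. Then a $U$-chain of length
$r\ge1$ exists with probability at most $\big(2em(r+1)p\big)^r$.
\end{lem}

\begin{proof}
A \emph{schedule} is a list $\kappa\in\{1,\dots,r+1\}^r$. For each schedule we
define a deterministic procedure which asks questions of the form
``is $v\in U$?'', never repeating a question. A position is \emph{found} when it
receives a positive answer. The $a$-th position found gets the \emph{label}
$\kappa_a$. As soon as $r$ positions are found, the procedure stops and
\emph{succeeds}.

The procedure works in rounds $j=1,\dots,r$. In round $j$, a position is
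\emph{blocking} if it has been found and its label is at least $j$. The round
goes through the elements $y\in Y$ in descending order.
\begin{itemize}
\item If $Q_y$ contains a blocking position, we pass to the next element.
\item Otherwise we \emph{inspect} $y$, that is, we ask about all positions of
$Q_y$ not asked about before, in some fixed order. If $Q_y$ now contains a blocking
position, we pass to the next element. If not, the round ends at $y$.
\end{itemize}
A round ends at $\min Y$ at the latest.

Every inspection finds a new position or ends a round. So there are at most $2r$
inspections, and at most $2rm$ questions. Given the previous answers, each answer
is positive with probability $p$. Hence, for a fixed schedule, the procedure
succeeds with probability at most
\[
   \binom{2rm}{r}p^r\le(2emp)^r\enspace.
\]
There are $(r+1)^r$ schedules. It remains to show that the procedure succeeds for
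some schedule whenever a $U$-chain $y_1,\dots,y_r$ exists.

Let $\lambda(v)$ be the least $j$ with $v\in Q_{y_j}$, and let $\lambda(v)=r+1$ if
there is no such $j$. Run the procedure, giving each position $v$ that is found the
label $\lambda(v)$. This is the run for a particular schedule, namely for the list
of labels so assigned, padded arbitrarily.

Suppose that round $j$ is completed and ends at $y$. All positions of $Q_y\cap U$
have been found, and none of them is blocking. This means
$Q_y\cap U\subseteq Q_{y_1}\cup\dots\cup Q_{y_{j-1}}$, and therefore
\[
   y\le\best_U(Q_{y_1}\cup\dots\cup Q_{y_{j-1}})<y_j\enspace.
\]
Thus the round has passed $y_j$, and $Q_{y_j}$ contains a found position $v$ with
$\lambda(v)\ge j$. As $v\in Q_{y_j}$, we have $\lambda(v)=j$.

So by the end of round $j$, positions with each of the labels $1,\dots,j$ have been
found. The procedure therefore finds $r$ positions before the end of round $r$.
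\end{proof}

\section{An oracle with students and an infinite hierarchy}

\begin{Th}\label{th:oracle}
There is an oracle $A$ with the following properties.
\begin{enumerate}
\item $A$ has students.
\item For every $k\ge1$ there are $\varepsilon>0$ and a language in the polynomial
time hierarchy relative to $A$ which is not accepted by any $\Sigma_k$-machine with
oracle $A$ in time $2^{\varepsilon n}$.
\end{enumerate}
\end{Th}

The oracle consists of a set $G$, which carries the hard languages, and of helper
sets $H_1,H_2,\dots$ for the students. We first define the helpers for an arbitrary
$G$, and then choose $G$.

\subsection{The helpers}

Let $m_1:=256$ and $m_{j+1}:=m_j^2$. Let $P_j$ be the set of strings of length
less than $m_j$. Given a set $G$ of strings and sets $U_j\subseteq P_j$, we will
define $H_j$ by recursion on $j$, and put
\[
  A:=\{0v\colon v\in G\}\cup\{1^{m_j}0u\colon j\ge1,\ u\in H_j\}\enspace.
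\]

We describe oracle circuits by binary strings, in such a way that the length of
the description bounds the number of inputs, the number of gates, and the length
of every query. A \emph{$j$-circuit} is a circuit with a description of length at
most $m_j$. Its queries to $A$ concern only $G\cap P_j$ and
$H_1,\dots,H_{j-1}$. We read its input as a number.

\begin{DEF}
For a $j$-circuit $D$, let $Y_D$ consist of $0$ and all inputs accepted by $D^A$. For
$y\in Y_D\setminus\{0\}$, let $Q_y$ be the set of those $v\in P_j$ for which $D^A$
queries $0v$ on input $y$. Let $Q_0:=\emptyset$. We call $U_j$ \emph{good} if for no
$j$-circuit there is a $U_j$-chain of length $m_j$.
\end{DEF}

\begin{DEF}
Let $D$ be a $j$-circuit, and let $\sigma$ be a partial function from $P_j$ to
$\{0,1\}$. The \emph{$\sigma$-evaluation} of $D$ on an input evaluates the gates in
order. It treats a query $0v$ as follows.
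\begin{itemize}
\item If $v\notin U_j$, the query is answered according to $G$.
\item If $v\in U_j\cap\dom(\sigma)$, it is answered by $\sigma(v)$.
\item Otherwise the evaluation stops and rejects.
\end{itemize}
All other queries are answered as in $A$, using $H_1,\dots,H_{j-1}$. Let
$y(D,\sigma)$ be the greatest input accepted in this way, or $0$ if there is none.
The set $H_j$ consists of the codes of all triples $(D,\sigma,a)$ such that the
$a$-th bit of $y(D,\sigma)$ is $1$.
\end{DEF}

\begin{observation}\label{obs:helper}
\mbox{}
\begin{enumerate}
\item
The sets $H_1,\dots,H_J$ are determined by $U_1,\dots,U_J$ and the sets
$G\cap(P_j\setminus U_j)$ for $j\le J$.
\item
Whether $U_j$ is good is determined by $G\cap P_j$ and $U_1,\dots,U_j$. The sets
$Y_D$ and $Q_y$ for $j$-circuits do not depend on $U_j$.
\item
If $\sigma$ agrees with the characteristic function of $G$, then
$y(D,\sigma)=\best_{U_j}(\dom(\sigma))$.
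\end{enumerate}
\end{observation}

\begin{lem}\label{lem:good}
Fix $G\cap P_j$ and $U_1,\dots,U_{j-1}$. Let $U_j$ contain each string in $P_j$
independently with probability $m_j^{-3}$. Then $U_j$ is good with probability at
least $1-2^{-m_j}$.
\end{lem}

\begin{proof}
Write $m=m_j$. By Observation~\ref{obs:helper}, 2., we can apply
Lemma~\ref{lem:sampling} with $r=m$ and $p=m^{-3}$. For each $j$-circuit, a chain of
length $m$ exists with probability at most $(2e(m+1)/m^2)^m\le8^{-m}$. There are
fewer than $2^{m+1}$ such circuits.
\end{proof}

\begin{lem}\label{lem:students}
If all $U_j$ are good, then $A$ has students.
\end{lem}

\begin{proof}
Let $F$ be a maximisation problem relative to $A$. From $x$ the student computes
an oracle circuit $D$ such that $Y_D$ is the set of numbers feasible for $x$. It
takes the least $j$ for which $D$ is a $j$-circuit. As $m_{j+1}=m_j^2$, the number
$m_j$ is polynomially bounded in $|x|$.

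Given a list $y_1,\dots,y_r$ of feasible numbers, the student evaluates $D^A$ on
its entries. This yields the restriction $\sigma$ of the characteristic function
of $G$ to $Q_{y_1}\cup\dots\cup Q_{y_r}$. The student reads the bits of
$y(D,\sigma)$ off $H_j$, and proposes this number. On other lists it proposes $0$.

All this takes polynomial time. By Observation~\ref{obs:helper}, 3., the proposals
are feasible and every dialogue is a $U_j$-chain. Initial segments of chains are
chains, so every dialogue is shorter than $m_j$.
\end{proof}

\subsection{The hard languages}

For $d,n\ge1$, the Sipser function $f_{d,n}$ has inputs $z_t$ for
$t\in\{0,1\}^{dn}$. It is defined by
\[
  f_{d,n}(z)=1\quad\Leftrightarrow\quad
  (\exists t_1)(\forall t_2)\dots(Qt_d)\ z_{t_1\dots t_d}=1\enspace,
\]
where the $t_a$ range over $\{0,1\}^n$. We use two results on circuits with
unbounded fan-in $\land$- and $\lor$-gates over literals.

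\begin{prop}\label{prop:circuits}
\mbox{}
\begin{enumerate}
\item \textup{(Yao \cite{Yao85}, H{\aa}stad \cite{Hastad}.)}
For every $h$ there are $d$ and $\delta>0$ such that, for large $n$, circuits of
depth $h$ computing $f_{d,n}$ have size at least $2^{2^{\delta n}}$.
\item \textup{(Ajtai and Ben-Or \cite{ABO}.)}
There is a constant $c_0$ with the following property. Assume that a random
circuit of depth $h$ and size $s$ computes a function of $N$ variables, with error
probability at most $1/10$ on each input. Then the function has a circuit of
depth $h+c_0$ and size polynomial in $s$ and $N$.
\end{enumerate}
\end{prop}

Each input of $f_{d,n}$ is coded into $G$ with two further quantifiers. Write the
strings of length $5dn$ as $tbc$, where $|t|=dn$ and $|b|=|c|=2dn$. Put
\[
   z^{G}_t=1\quad:\Leftrightarrow\quad(\forall b)(\exists c)\ tbc\in G\enspace,
   \qquad
   L_d:=\{1^n\colon f_{d,n}(z^G)=1\}\enspace.
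\]
Then $L_d$ lies in $\sip{d+2}$ relative to $A$.

For $k\ge1$, let $d=d(k)$ and $\delta$ be given by
Proposition~\ref{prop:circuits}, 1., for $h=k+2+c_0$. Fix a rational number
$\varepsilon=\varepsilon(k)$ with $0<\varepsilon<\min(\delta,1/12)$. The next lemma
provides one step of the diagonalisation.

\begin{lem}\label{lem:stage}
Let $G\cap P_{j_0}$ and good sets $U_1,\dots,U_{j_0}$ be given. Let $M$ be a
$\Sigma_k$ oracle machine, clocked at time $2^{\varepsilon(k)n}$. For all large $n$,
these data can be extended to $G\cap P_J$ and good sets $U_1,\dots,U_J$, for some
$J>j_0$, such that $M^A$ and $L_{d(k)}$ disagree on $1^n$ however the construction
is continued.
\end{lem}

\begin{proof}
Put $T:=2^{\varepsilon n}$, $N:=2^{dn}$ and $w:=N^2$. Let $n$ be so large that
$m_{j_0}<5dn\le T$. Let $J$ be least with $m_J>T$, so that $m_J\le T^2$. On input
$1^n$, the machine can only query $G\cap P_J$ and $H_1,\dots,H_J$. All strings
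which we add to $G$ will have length $5dn$.

\medskip\noindent
\textbf{The random experiment.}
We make the following choices independently.
\begin{itemize}
\item For all $t$ and $b$, choose $c(t,b)\in\{0,1\}^{2dn}$ uniformly.
\item For all $t$, choose $b_t\in\{0,1\}^{2dn}$ uniformly. We call
$v_t:=t\,b_t\,c(t,b_t)$ the \emph{marked string} of $t$.
\item For $j_0<j\le J$, choose $U_j$ as in Lemma~\ref{lem:good}.
\end{itemize}
Let $\omega$ denote the outcome. For $z\in\{0,1\}^N$, let $G(z)$ be the given part of
$G$ together with all strings $t\,b\,c(t,b)$, except for those $v_t$ with $z_t=0$.
Then $z^{G(z)}=z$.

Let $\mathrm{Bad}_z$ be the event that, for $G=G(z)$, one of the new sets $U_j$ is not
good. The new sets are independent of $G(z)$. Hence, by Lemma~\ref{lem:good},
\begin{equation}\label{eq:bad}
   \Pr[\mathrm{Bad}_z]\le\sum_j2^{-m_j}\le2^{-255}\qquad\text{for every }z\enspace.
\end{equation}

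Call a string of length $5dn$ \emph{hidden} if it lies in $U_j$ for all $j\le J$ with
$m_j>5dn$. All these $j$ are greater than $j_0$. So the strings are hidden
independently, each with the same probability
\[
   p\ \ge\ \prod_{j\le J}m_j^{-3}\ \ge\ m_J^{-6}\ \ge\ T^{-12}\ \ge\ 1/N\enspace.
\]
Let $E$ be the event that all $N$ marked strings are hidden. It does not refer to
$z$, and it has probability $p^N$.

\medskip\noindent
\textbf{Conditioning on $E$ keeps the sets good.}
Fix $z$, and condition on the value of $G(z)$. The marked strings are then
independent, and $v_t$ is uniformly distributed on a set $V_t$ of $w$ strings which
is determined by $G(z)$. Indeed, if $z_t=1$, then $V_t$ consists of the $w$ strings
$t\,b\,c(t,b)$, because $G(z)$ carries no information about $b_t$. If $z_t=0$, then
$G(z)$ determines $b_t$ but carries no information about $c(t,b_t)$, and $V_t$
consists of all strings $t\,b_t\,c$.

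Let $X_t$ be the number of hidden strings in $V_t$. Given $G(z)$ and the sets $U_j$,
the probability of $E$ is $\prod_t(X_t/w)$. The event $\mathrm{Bad}_z$ is determined
by these data. Therefore
\[
  \Pr[\mathrm{Bad}_z\mid E]
  =\mathbb E\Big[1_{\mathrm{Bad}_z}\cdot\prod_t\frac{X_t}{wp}\Big]\enspace.
\]
The sets $V_t$ are pairwise disjoint. So, given $G(z)$, the $X_t$ are independent and
binomially distributed with parameters $w$ and $p$. Using $wp\ge N$ we get
\[
  \mathbb E\Big[\prod_t\Big(\frac{X_t}{wp}\Big)^2\Big]
  \le\Big(1+\frac1{wp}\Big)^N\le e\enspace.
\]
The Cauchy--Schwarz inequality and \eqref{eq:bad} now give
\begin{equation}\label{eq:conditional}
   \Pr[\mathrm{Bad}_z\mid E]\le\sqrt{e\cdot2^{-255}}<1/10
   \qquad\text{for every }z\enspace.
\end{equation}

\medskip\noindent
\textbf{The machine errs.}
Fix $\omega\in E$. The sets $G(z)$ for different $z$ differ only in marked strings,
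and these are hidden. By Observation~\ref{obs:helper}, 1., the helpers
$H_1,\dots,H_J$ do not depend on $z$. Each bit of $G(z)$ is a constant or one of the
variables $z_t$. By the usual translation of alternating machines into circuits
\cite{FSS}, whether $M$ accepts $1^n$ is thus computed by a circuit $C_\omega(z)$ of
depth $k+2$ and size $2^{O(T)}$.

Suppose that $C_\omega(z)=f_{d,n}(z)$ holds whenever $\omega\in E\setminus
\mathrm{Bad}_z$. Draw $\omega$ conditioned on $E$. By \eqref{eq:conditional}, the
random circuit $C_\omega$ computes $f_{d,n}$ with error probability below $1/10$ on
each input. By Proposition~\ref{prop:circuits}, 2., $f_{d,n}$ then has a circuit of
depth $k+2+c_0$ and size $2^{O(T)}$. As $\varepsilon<\delta$, this contradicts the
choice of $d$ when $n$ is large.

Hence there are $z$ and $\omega\in E\setminus\mathrm{Bad}_z$ with
$C_\omega(z)\neq f_{d,n}(z)$. We put $G\cap P_J:=G(z)$ and take the sets $U_j$ from
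$\omega$. By Observation~\ref{obs:helper}, later choices affect neither the goodness
of these sets, nor the answer of $M$, nor the membership of $1^n$ in $L_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:oracle}]
Start with $G\cap P_1=\emptyset$ and a good set $U_1$, which exists by
Lemma~\ref{lem:good}. Enumerate all pairs consisting of a number $k$ and a
$\Sigma_k$ oracle machine clocked at time $2^{\varepsilon(k)n}$, each pair infinitely
often. Apply Lemma~\ref{lem:stage} to these pairs in turn, with increasing $n$.

In the limit, $G$ and all $U_j$ are defined, and all $U_j$ are good. So $A$ has
students by Lemma~\ref{lem:students}. Every $\Sigma_k$-machine with oracle $A$ and
time bound $2^{\varepsilon(k)n}$ disagrees with $L_{d(k)}$ on infinitely many inputs.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{cor:oracle}
For the oracle $A$ of Theorem~\ref{th:oracle} the following hold.
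\begin{enumerate}
\item The polynomial time hierarchy relative to $A$ is infinite.
\item $\rS^1_2(\alpha)+\Univ(A)$ proves $\rT^1_2(\alpha)$.
\item For no $i\ge1$ does $\rT^i_2(\alpha)+\Univ(A)$ prove $\rS^{i+1}_2(\alpha)$.
\item Relative to $A$, we have $\Pt^\NP=\Pt^\NP[O(\log n)]$ and $\PLS=\FP$, and every
$\NP$ search problem is easy on average.
\end{enumerate}
\end{cor}

\begin{proof}
The first claim holds because $L_{d(k)}$ is not in $\sip k$ relative to $A$. The second
follows from Corollary~\ref{cor:level1}, and the fourth from
Observation~\ref{obs:classes} and Theorem~\ref{th:average}.

For the third claim we use the theorem of \cite{KPT} in relativised form: if
$\rT^i_2(\alpha)+\Univ(A)$ proves $\rS^{i+1}_2(\alpha)$, then
$\sip{i+1}\subseteq\Delta^{\mathrm p}_{i+1}/\mathrm{poly}$ holds relative to $A$, and the
hierarchy relative to $A$ collapses. The proof given there applies Herbrand's
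theorem to a universal theory of the functions in $\FP^{\sip i}$, and uses only that
this theory is true. So it is not affected by the oracle or by the additional
axioms $\Univ(A)$. The conclusion contradicts the first claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} K.~Aehlig and A.~Beckmann. On the computational complexity of
cut-reduction. Preprint, arXiv, December 2007.

\bibitem{ABO} M.~Ajtai and M.~Ben-Or. A theorem on probabilistic constant depth
computations. In \emph{Proc.\ STOC}, 1984.

\bibitem{BT} A.~Bogdanov and L.~Trevisan. Average-case complexity.
\emph{Found.\ Trends Theor.\ Comput.\ Sci.}, 2(1), 2006.

\bibitem{BFKRV} H.~Buhrman, L.~Fortnow, M.~Kouck\'y, J.~Rogers and
N.~Vereshchagin. Does the polynomial hierarchy collapse if onto functions are
invertible? \emph{Theory Comput.\ Syst.}, 46, 2010.

\bibitem{Buss86} S.~R. Buss. \emph{Bounded Arithmetic}. Bibliopolis, 1986.

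\bibitem{Buss95} S.~R. Buss. Relating the bounded arithmetic and polynomial time
hierarchies. \emph{Ann.\ Pure Appl.\ Logic}, 75, 1995.

\bibitem{BK} S.~R. Buss and J.~\krajicek. An application of Boolean complexity to
separation problems in bounded arithmetic. \emph{Proc.\ London Math.\ Soc.}, 69,
1994.

\bibitem{CT} S.~Cook and N.~Thapen. The strength of replacement in weak
arithmetic. \emph{ACM Trans.\ Comput.\ Log.}, 7, 2006.

\bibitem{FSS} M.~Furst, J.~Saxe and M.~Sipser. Parity, circuits, and the
polynomial-time hierarchy. \emph{Math.\ Systems Theory}, 17, 1984.

\bibitem{Hastad} J.~H{\aa}stad. Almost optimal lower bounds for small depth
circuits. In \emph{Proc.\ STOC}, 1986.

\bibitem{HN} S.~Hirahara and M.~Nanashima. On worst-case learning in relativized
Heuristica. In \emph{Proc.\ FOCS}, 2021.

\bibitem{HY} P.~Hub\'a\v{c}ek and E.~Yogev. Hardness of continuous local search:
query complexity and cryptographic lower bounds. In \emph{Proc.\ SODA}, 2017.

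\bibitem{Imp} R.~Impagliazzo. Relativized separations of worst-case and
average-case complexities for NP. In \emph{Proc.\ CCC}, 2011.

\bibitem{IL} R.~Impagliazzo and L.~Levin. No better ways to generate hard NP
instances than picking uniformly at random. In \emph{Proc.\ FOCS}, 1990.

\bibitem{JT} O.~Je\v{z}il and D.~Tsintsilidas. Parallelism and adaptivity in
Student-Teacher witnessing. arXiv:2602.19934, 2026.

\bibitem{Kra92} J.~\krajicek. No counter-example interpretation and interactive
computation. In \emph{Logic from Computer Science}, Springer, 1992.

\bibitem{Kra93} J.~\krajicek. Fragments of bounded arithmetic and bounded query
classes. \emph{Trans.\ Amer.\ Math.\ Soc.}, 338, 1993.

\bibitem{Kra95} J.~\krajicek. \emph{Bounded Arithmetic, Propositional Logic, and
Complexity Theory}. Cambridge University Press, 1995.

\bibitem{Kra11} J.~\krajicek. On the proof complexity of the Nisan--Wigderson
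generator based on a hard $\NP\cap\mathrm{coNP}$ function. \emph{J.\ Math.\ Log.},
11, 2011.

\bibitem{KPS} J.~\krajicek, P.~Pudl\'ak and J.~Sgall. Interactive computations of
optimal solutions. In \emph{Proc.\ MFCS}, 1990.

\bibitem{KPT} J.~\krajicek, P.~Pudl\'ak and G.~Takeuti. Bounded arithmetic and the
polynomial hierarchy. \emph{Ann.\ Pure Appl.\ Logic}, 52, 1991.

\bibitem{Krentel} M.~Krentel. The complexity of optimization problems.
\emph{J.\ Comput.\ System Sci.}, 36, 1988.

\bibitem{NW} N.~Nisan and A.~Wigderson. Hardness vs randomness.
\emph{J.\ Comput.\ System Sci.}, 49, 1994.

\bibitem{PS} J.~Pich and R.~Santhanam. Strong co-nondeterministic lower bounds
for NP cannot be proved feasibly. In \emph{Proc.\ STOC}, 2021.

\bibitem{Pud92} P.~Pudl\'ak. Some relations between subsystems of arithmetic and
complexity of computations. In \emph{Logic from Computer Science}, Springer, 1992.

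\bibitem{Yao82} A.~C. Yao. Theory and applications of trapdoor functions. In
\emph{Proc.\ FOCS}, 1982.

\bibitem{Yao85} A.~C. Yao. Separating the polynomial-time hierarchy by oracles.
In \emph{Proc.\ FOCS}, 1985.

\bibitem{Zambella} D.~Zambella. Notes on polynomially bounded arithmetic.
\emph{J.\ Symbolic Logic}, 61, 1996.

\end{thebibliography}

\end{document}
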